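# Exponential growth for the 2D Boussinesq equations with zero diffusivity

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We consider

$$u_t-\Delta u+u\cdot\nabla u+\nabla\pi=\rho e_2,\qquad \rho_t+u\cdot\nabla\rho=0,\qquad \nabla\cdot u=0.\tag{1.1}$$

Data in $H^2\times H^1$ give a unique global solution [HKZ]. To my knowledge, the best previous results on the growth of $\|\rho(t)\|_{H^1}$ are the following.

- **Torus.** Kukavica and Wang [KW] proved the bound $Ce^{Ct}$, on $\mathbb T^2$ and on bounded domains, and conjectured that it is sharp. The known lower bounds are algebraic. Kiselev, Park and Yao [KPY] constructed solutions with $\limsup t^{-1/6}\|\rho\|_{H^1}=\infty$.
- **Bounded domains.** After the bounds $e^{Ct^2}$ of Ju [J] and $e^{Ct}$ of [KW], Kukavica, Massatt and Ziane [KMZ] proved $C_\varepsilon e^{\varepsilon t}$ for no-slip conditions (see also [AKZ]). They left open whether $\exp(Ct^\alpha)$ holds for some $\alpha<1$. Such a bound is proved in [KPY, Proposition 2.4] on $\mathbb T^2$ and $\mathbb R^2$, under symmetry and sign assumptions.
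- **Plane.** For general data, [KW] gives $\exp(Ct^{1+\beta}\log t)$ with $\beta\approx0.29$.

The main result of this paper is that the conjecture of [KW] is true on the torus.

**Theorem A.** There are mean-zero data $(u_0,\rho_0)$, arbitrarily small in $H^2(\mathbb T^2)\times H^1(\mathbb T^2)$, whose solution satisfies, for some $c>0$,
$$\|\nabla\rho(t)\|_{L^2}\ge ce^{ct}\qquad\text{for all }t\ge0 .$$

In the other two settings we lower the upper bound. Theorem B answers the question of [KMZ].

**Theorem B.** Consider a smooth bounded domain with no-slip conditions, or a simply connected one with the Lions conditions $u\cdot n=\operatorname{curl}u=0$. Let $(u_0,\rho_0)\in H^2\times H^1$, with $u_0$ divergence-free and satisfying the boundary conditions. Then
$$\|\rho(t)\|_{H^1}\le C\exp\big(Ct^{3/4}\log^{1/4}(2+t)\big).$$
If $\rho_0$ is also bounded, the logarithm can be removed.

**Theorem C.** On $\mathbb R^2$, every solution with data in $H^2\times H^1$ satisfies
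$$\|\rho(t)\|_{H^1}\le C\exp\big(Ct\sqrt{\log(2+t)}\big).$$

The data in Theorem A lie in the class considered in [KW] and are not claimed to be smooth. I do not know whether Theorems B and C are optimal.

**Method and credit.** For Theorem A we construct a steady state with a saddle point. We then add infinitely many high-frequency density packets, one at a time, so that the $n$-th is stretched exponentially until time $n$. The difficulty is to keep the velocity near the steady state forever. We achieve this by prescribing each packet at $t=\infty$, as Caglioti and Maffei [CM] did for Landau damping. We also borrow:

- thin layers that create cat's eyes (Lin–Zeng [LZ]);
- Gevrey regularity as a way to overcome echoes (as in [BM]);
- norms on formal series (Boutet de Monvel–Krée [BK]) and iterated commutators (Nelson [N]);
- high-frequency packets that turn Lagrangian stretching into norm growth (Bourgain–Li [BL]).

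Sections 2–7 prove Theorem A. Section 8 is independent of them and proves Theorems B and C.

## 2. Setting

Write $\langle t\rangle=1+|t|$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. Let $\mathbb P$ be the Leray projector. For noninteger $a$, $C^a$ is the Hölder space. Let $G$ be the intersection of the Gevrey classes of all orders $\lambda>1$; it contains cutoff functions.

If $(u,\rho)$ solves
$$\mathcal R(u,\rho):=\mathbb P[\epsilon(u_t+u\cdot\nabla u)-\Delta u-\rho e_2]=0,\qquad \rho_t+u\cdot\nabla\rho=0,\tag{2.1}$$
then $\epsilon(u,\rho)(\epsilon t,x)$ solves (1.1). We solve (2.1) on $M=\mathbb R/\mathbb Z\times\mathbb R/m^{-1}\mathbb Z$ for a large integer $m$.

All velocities are divergence-free, and all velocities and densities are odd under $x\mapsto-x$. Thus $u=\nabla^\perp\psi$ with $\psi$ even and of mean zero, and $\mathcal R=0$ reads
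$$\epsilon(\partial_t\Delta\psi+\{\psi,\Delta\psi\})-\Delta^2\psi=\partial_1\rho.\tag{2.2}$$

Let $(\bar u,\bar\rho)$ be a smooth steady state, with stream function $\bar\psi$ and flow $\bar\Phi_s$. A closed annulus $A$ foliated by regular closed streamlines has action-angle coordinates $(h,\phi)$, with $\phi\in\mathbb R/\mathbb Z$, $\{h,\phi\}=1$ and $\bar u\cdot\nabla=\Omega(h)\partial_\phi$. We call $A$ a *twist annulus* if $\Omega'\ne0$ on $A$ and $A\cap(-A)=\emptyset$. On $-A$ we use the reflected coordinates, and we write $\pm A=A\cup(-A)$.

A *core* is a symmetric finite disjoint union $K$ of twist annuli whose interior contains $\operatorname{supp}\nabla\bar\rho$. On each of these annuli $\bar\rho=F(\bar\psi)$, where $F$ depends on the annulus.

For a steady state with a core, define
$$\mathcal Sw=-\Delta w+\epsilon\mathbb P(\bar u\cdot\nabla w+w\cdot\nabla\bar u),\qquad \mathcal K(s)w=(w\cdot\nabla\bar\rho)\circ\bar\Phi_s,$$
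$$\hat{\mathcal K}(\zeta)=\int_0^\infty e^{\zeta s}\mathcal K(s)\,ds,\qquad D(\zeta)=\epsilon\zeta+\mathcal S-\mathbb Pe_2\hat{\mathcal K}(\zeta):H^{3/4}\to H^{-5/4}.$$

For area-preserving maps $\Phi,\Phi'$ we have
$$\|\varphi\circ\Phi-\varphi\circ\Phi'\|_{L^2(E)}\le C\|\Phi-\Phi'\|_{L^\infty(E)}\|\nabla\varphi\|_{L^2}.\tag{2.3}$$
This follows by bounding difference quotients of $\varphi$ by the maximal function of $\nabla\varphi$.

**Lemma 2.1.** We have $\|\mathcal K(s)\|_{H^{1/4}\to H^{-5/4}}\le C\langle s\rangle^{-5/4}$. In this operator norm, $\hat{\mathcal K}$ is continuous on $\operatorname{Re}\zeta\le0$ and vanishes at infinity. It depends continuously, uniformly in $\zeta$, on the steady state (in $C^{10}$, with continuously varying core). It extends analytically to $|\operatorname{Im}\zeta|<\omega_1:=2\pi\min_K|\Omega|$, and
$$\hat{\mathcal K}(0)\nabla^\perp\varphi=F'(\bar\psi)(\varphi-\langle\varphi\rangle_\phi),$$
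where $\langle\cdot\rangle_\phi$ is the average in $\phi$.

*Proof.* Let $w=\nabla^\perp\varphi$ and $g=\bar\rho'(h)\varphi$. In the coordinates $(\Omega,\phi)$ we have $\mathcal K(s)w=-\partial_\phi g(\Omega,\phi+\Omega s)$. The decay follows by Fourier transform, because $(|l|+|\xi|)(|l|+|\xi+ls|)\ge cl^2\langle s\rangle$.

By (2.3) and duality, $\mathcal K(s)$ is norm continuous in $s$ and in the steady state. Dominated convergence and the Riemann–Lebesgue lemma give the continuity and decay of $\hat{\mathcal K}$. The remaining claims follow from
$$\hat{\mathcal K}(\zeta)w=\sum_{l\neq0}\frac{2\pi il}{\zeta+2\pi il\Omega}\,g_l(h)e^{2\pi il\phi}.\qquad\square$$

In particular, $D(\zeta)$ is Fredholm of index zero.

## 3. A steady state with a saddle

**Proposition 3.1.** There is $m$ such that, for all small $\epsilon>0$, (2.1) has a steady state of class $G$, bounded in $C^{10}$ uniformly in $\epsilon$, with a core $K$ and the following properties.

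**(a)** $\bar\psi$ has a nondegenerate saddle $x_*$. Let $W_\kappa$ be the component of $\{|\bar\psi-\bar\psi(x_*)|<\kappa\}$ containing $x_*$. For small $\kappa$, every streamline in $W_\kappa$, except those on countably many levels, lies in the interior of a twist annulus.

**(b)** $D(0)$ is invertible.

**(c)** For some $\gamma_0\in(0,1)$ and $L_0\ge0$, we have $\|D(\zeta)^{-1}\|\le C|\operatorname{Re}\zeta|^{-L_0}$ when $-\gamma_0\le\operatorname{Re}\zeta<0$.

*Proof.* Until Step 5 we take $\epsilon=0$. The parameters are chosen in the order $m,\delta,a,\epsilon$.

**Step 1: shear flows.** Let $d=1/8$. Choose a smooth odd function $V_0$ on $\mathbb R/\mathbb Z$, equal to $x-d$ on $[d/4,2d]$. We require that its zeros are simple, that its critical points are nondegenerate, and that it is a polynomial of degree at most two near each of them.

Let $\chi$ be smooth, equal to $1$ on $[0,7d/4]$ and to $0$ on $[2d,1/2]$. Let $K_0\subset\{V_0V_0'\neq0\}$ be a symmetric finite union of closed intervals, at distance at least $2d/3$ from $\pm d$, whose interior contains the supports of $V_0'''$ and $\chi'$.

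Let $b$ be smooth, positive on $(5,6)$ and zero elsewhere. Let $B'''=b$, with $B=0$ on $(-\infty,5]$. Define an odd function $V$ by
$$V=V_0-\mu\delta^3\chi(x)B\big((x-d)/\delta\big)\quad\text{on }[0,1/2].$$
Then $u=(0,V(x_1))$, $\rho^{\rm sh}=-V''$ is a steady state. Put $q=-V'''$.

On the two *layers* $x=\pm(d+\delta y)$, $4\le y\le7$, we have $q=\mu b(y)$. On $K_0$, $V\to V_0$ smoothly as $\delta\to0$ with $\mu$ bounded. Let $K_1$ be the union of $K_0$ and the layers. Then $\{x_1\in K_1\}$ is a core, with $\omega_1=4k_1\delta$, where $k_1=2\pi m$.

On the mode $e^{ikx_2}$, $0\ne k\in k_1\mathbb Z$, the operator $\Gamma=-\partial_1\Delta^{-2}$ is convolution with the periodization $\Gamma_k$ of $xe^{-|kx|}/(4|k|)$. The equation $D(-ikc)\nabla^\perp\varphi=0$ becomes
$$\varphi=T_k(c)\varphi:=\Gamma_k*\frac{q\varphi}{V-c},$$
where a boundary value is taken for real $c$. The mode $k=0$ has no kernel.

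We let $T_k(c)$ act on $C^{1/2}(\mathbb R/\mathbb Z)$, which contains the modes of any $\varphi\in H^{7/4}$. We have $\|\Gamma_k\|_{\rm Lip}\le C/|k|$, and Cauchy integrals of compactly supported Hölder functions are bounded. Hence, uniformly in $c$ and small $\delta$, the part of $T_k(c)$ coming from $K_0$ has norm at most $C/|k|$, and the part coming from the layers has norm at most $C|\mu|/|k|$. We take $m$ so large that the first bound is at most $1/2$.

Let $T_k^0$ be $T_k(0)$ for $V=V_0$. Let $\Gamma_k^*(x,x')$ be the kernel of $(1-T_k^0)^{-1}\Gamma_k$; it changes sign under $(x,x')\mapsto(-x,-x')$. Put $\alpha_k=\Gamma_k^*(d,d)$ and $\beta_k=\Gamma_k^*(d,-d)$.

With distances taken in $\mathbb R/\mathbb Z$, the $j$-th term of the Neumann series, $j\geq1$, is at most $(C/|k|)^{j+1}\max_{p\in K_0}e^{-|k|(|x-p|+|p-x'|)}$. Therefore
$$\beta_k=\frac{d}{2|k|}e^{-2|k|d}\big(1+O(|k|^{-1})\big),\qquad|\alpha_k|\le Ck^{-2}e^{-4|k|d/3}.$$
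Choose $\varpi\in\{\alpha_{k_1}-\beta_{k_1},\,\alpha_{k_1}+\beta_{k_1}\}$ with $|\varpi|=|\alpha_{k_1}|+|\beta_{k_1}|$. Put $I_j=\int b(y)y^{-j}dy$ and $\mu_0=1/(\varpi I_1)$. Then
$$\sup_{|k|\ge2k_1}|\mu_0|(|\alpha_k|+|\beta_k|)\to0\qquad(m\to\infty).\tag{3.1}$$

**Step 2: the spectrum.** *For $(\delta,\mu)$ near $(0,\mu_0)$, the operator $1-T_k(c)$ is invertible for all real $c$ if $|k|\ge2k_1$, and for real $|c|\ge3\delta$ if $|k|=k_1$.*

By the norm bounds, only finitely many $k$ need to be checked. By compactness it suffices to consider sequences with $\delta\to0$, $\mu\to\mu_0$ and $c/\delta\to\tilde c\in[-\infty,\infty]$. Put $\mathcal C(z)=\int b(y)(y-z)^{-1}dy$. The layer part of $T_k(c)$ converges in norm to
$$\varphi\mapsto\mu_0\big[\mathcal C(\tilde c)\varphi(d)\Gamma_k(\cdot-d)-\mathcal C(-\tilde c)\varphi(-d)\Gamma_k(\cdot+d)\big].$$
If $\tilde c$ is infinite, this vanishes and we are done. Otherwise the $K_0$ part converges to $T_k^0$, and the limit of $1-T_k(c)$ is invertible exactly when
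$$\det\left[1-\mu_0\begin{pmatrix}\alpha_k&-\beta_k\\-\beta_k&\alpha_k\end{pmatrix}\begin{pmatrix}\mathcal C(\tilde c)&0\\0&\mathcal C(-\tilde c)\end{pmatrix}\right]\ne0.$$
For $|k|\ge2k_1$ this follows from (3.1).

For $|k|=k_1$ we may assume $\tilde c\ge3$. Put $\theta=\alpha_{k_1}/\varpi\in[0,1)$ and $g_\pm=\mathcal C(\pm\tilde c)/I_1$, so that $0<g_-<1$. The determinant equals
$$(1-\theta g_-)(1-\Theta g_+),\qquad\Theta=\theta+\frac{(1-\theta)^2g_-}{1-\theta g_-}>0.$$
It is nonzero in each case:

- If $\tilde c\ge6$, then $g_+<0$.
- If $5<\tilde c<6$, then $g_+$ is not real.
- If $3\le\tilde c\le5$, then $g_+>2$ and $g_-\ge1/2$, so $\Theta\ge(1+\theta^2)/2$ and $\Theta g_+>1$.

This proves the claim. In particular, for the shear flow,
$$D(i\omega)\text{ is invertible for real }|\omega|\ge\omega_0:=3k_1\delta,\qquad\text{and}\qquad\omega_0<\omega_1.\tag{3.2}$$

**Step 3: bifurcation.** Let $\xi(p,x_2)$, $p\in K_1$, be a small odd $C^1$ function with zero mean in $x_2$. Define $\rho_\xi(p+\xi,x_2)=\rho^{\rm sh}(p)$, extended by constants across the gaps, and put $\psi_\xi=\Gamma\rho_\xi$.

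Let $\Pi$ remove the mean in $x_2$, let $\mathcal G$ be the kernel of $\Delta^{-2}$, and write $\xi'=\xi(p',x_2')$. We obtain a steady state if
$$\mathcal F(\xi,\mu):=\Pi[\psi_\xi(p+\xi,x_2)]=-\Pi\iint q(p')\,\mathcal G(p-p'+\xi-\xi',x_2-x_2')\,dp'dx_2'$$
vanishes.

The kernel $\mathcal G$ is analytic apart from a singularity $|x|^2\log|x|/(8\pi)$, so $|\nabla^j\mathcal G|\le C^jj!|x|^{2-j}$ for $j\ge3$. Expanding in $\xi-\xi'$ shows that $\mathcal F$ is analytic, with values in the even $C^1$ functions of zero mean in $x_2$. Its linear part $V\xi-\Gamma(q\xi)$ is Fredholm of index zero.

Put $\xi=\delta g$ on the layers and $\xi=\delta^2g$ on $K_0$, and expand $\delta^{-2}\mathcal F$ in $g$. For bounded $g$ we have $\int|q\xi'|dp'=O(\delta^2)$. As $\delta\to0$, the following statements hold in the supremum norm.

- The linear part and its $\mu$-derivative converge in operator norm on each mode.
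- The quadratic part is $\frac12\delta^{-2}V'\Pi\xi^2+O(\delta)$. It converges to $\frac12\Pi g^2$ on the layers and to $0$ on $K_0$.
- The cubic part is $O(\delta)$ if the Lipschitz constant of $\xi$ stays bounded. Indeed, $|\nabla^3\mathcal G||\xi-\xi'|^3$ is always $O(\delta^2)$, it is $O(\delta^3)$ for $p'\in K_0$, and the layers have width $O(\delta)$.

The limiting equation is linear on $K_0$. Eliminating that part leaves, on the layer near $d$,
$$yg+\tfrac12\Pi g^2=\mu\,\mathcal W\!\int b\,g\,dy,\tag{3.3}$$
where $\mathcal W\cos kx_2=(\alpha_k-\beta_k)\cos kx_2$ and $\mathcal W\sin kx_2=(\alpha_k+\beta_k)\sin kx_2$.

Let $e$ be whichever of $\cos k_1x_2$ and $\sin k_1x_2$ has eigenvalue $\varpi$. At $\mu=\mu_0$ the linearization of (3.3) has kernel spanned by $g_1=e/y$. Its cokernel is given by pairing with $be/y$. The crossing is transversal because $\varpi I_1^2\ne0$.

Substitute $g=ag_1+a^2g_2+\dots$ and $\mu=\mu_0+\mu_2a^2+\dots$. By (3.1), $g_2=-\Pi e^2/(2y^3)+o(1)$ as $m\to\infty$. The mean of $e^2\Pi e^2$ is $1/8$, so solvability at order $a^3$ gives
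$$\tfrac12\mu_2\varpi I_1^2=-I_5/16+o(1).$$
We fix $m$ so large that $\mu_2\ne0$.

By the convergence above, for small $\delta$ there is $\mu_\delta\to\mu_0$ at which the linear part of $\mathcal F$ has a simple, transversal kernel in the mode $k_1$. By Step 2 it has no kernel in the other modes. The kernel vector $\xi_1=\Gamma(q\xi_1)/V$ has bounded Lipschitz constant, since $\Gamma(q\xi_1)=O(\delta^2)$ in $C^1$.

The Crandall–Rabinowitz theorem on bifurcation from a simple eigenvalue [CR] gives a smooth branch $(\xi(a),\mu(a))$ of zeros of $\mathcal F$. The coefficient $\mu''(0)/2$ is determined by the three parts above, on the modes $k_1$ and $2k_1$. It therefore converges to $\mu_2$, and we fix $\delta$ so small that it is nonzero.

For small $a\ne0$, the derivative $D_\xi\mathcal F$ is invertible on the branch. Indeed, the Lyapunov–Schmidt equation has the form $af(a,\mu)=0$ with $f_\mu\ne0$, and its $a$-derivative on the branch is $-a\mu'(a)f_\mu\ne0$.

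**Step 4: properties of the branch.** On each deformed annulus, $\rho=\rho^{\rm sh}(p(\psi))$, where $p(E)$ is the mean abscissa of the level curve $\{\psi=E\}$. Thus $\rho$ is as regular as $\psi=\Gamma\rho$. By bootstrapping, the solutions are smooth and converge smoothly to the shear flow as $a\to0$. For small $a$ they have a core, and they satisfy (3.2) by Lemma 2.1.

Suppose that $D(0)\nabla^\perp\varphi=0$. On the displaced curves put $\dot\xi=-(\varphi-\langle\varphi\rangle_\phi)/\partial_1\psi$. This has zero mean in $x_2$, because $dx_2/\partial_1\psi$ is proportional to $d\phi$. The corresponding variation of $\rho_\xi$ is $F'(\varphi-\langle\varphi\rangle_\phi)$, so the variation of $\psi_\xi$ is $\varphi$. Hence
$$D_\xi\mathcal F\,\dot\xi=\Pi[\dot\xi\,\partial_1\psi+\varphi]=0.$$
So $\dot\xi=0$, and then $\varphi=0$. This proves (b).

In the strip $|x_1-d|\le\delta$ the density is constant, and
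$$\psi=\text{const}+\tfrac12(x_1-d)^2+a\varphi_1+O(a^2)\quad\text{in }C^2.$$
Here $\varphi_1(d,\cdot)$ is a sinusoid of frequency $k_1$. It is nonzero because $\delta^{-2}\varphi_1(d,\cdot)\to-e$. Fix a small $a\ne0$. Then the strip contains exactly two critical points, a nondegenerate minimum and a nondegenerate saddle, and it contains $\overline{W_\kappa}$ in its interior for small $\kappa$.

**Step 5: inertia and Gevrey regularity.** Regard
$$\epsilon\{\psi,\Delta\psi\}-\Delta^2\psi-\partial_1F(\psi)=0$$
as an equation in $(\psi,F,\epsilon)\in H^{20}\times C^{22}\times\mathbb R$, with values in $H^{16}$. We allow symmetric variations of $F$ supported in the interior of the core.

The $\psi$-derivative is Fredholm. The derivative in $(\psi,F)$ is onto, since on the direction $(\varphi,-F'\langle\varphi\rangle_\phi)$ it equals $\operatorname{curl}D(0)\nabla^\perp\varphi$. So finitely many variations $\dot F_i$ cover the cokernel of the $\psi$-derivative, and by density we may take them in $G$.

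Replace $F$ by a close mollification in $G$. For small $\epsilon$, the implicit function theorem gives a nearby solution after a small combination of the $\dot F_i$ is added to $F$. Smooth solutions of elliptic equations with Gevrey (or analytic) nonlinearities are Gevrey of the same order (or analytic) [F]. So this solution is in $G$, and it is analytic in the strip.

The picture in the strip persists. On each family of closed streamlines in $W_\kappa$, the period is analytic and tends to infinity at the separatrix. The zeros of $\Omega'$ are therefore isolated, which gives (a).

By Lemma 2.1, for $-1\le\operatorname{Re}\zeta\le0$ and large $|\operatorname{Im}\zeta|$, the operator $D(\zeta)$ is a small perturbation of $\epsilon\zeta-\Delta$. It has a bounded inverse there, uniformly in small $\epsilon$. For bounded $\zeta$ it depends continuously on $\epsilon$ and the steady state. Hence (b) and (3.2) persist.

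It follows that $D^{-1}$ is bounded for $|\operatorname{Im}\zeta|\ge\omega_0$ in a thin strip to the left of the imaginary axis. On $|\operatorname{Im}\zeta|<\omega_1$ it is meromorphic, by (b) and the analytic Fredholm theorem. This gives (c). $\square$

From now on, $\epsilon$ and this steady state are fixed.

## 4. Linear estimates

Put
$$\mathcal Kw(t)=\int_0^\infty\mathcal K(s)w(t+s)\,ds,\qquad\mathcal Lw=\epsilon w_t+\mathcal Sw-\mathbb P(e_2\mathcal Kw).$$
The operator $\mathcal L$ is the linearization of (2.1), with the density prescribed at $t=\infty$.

**Lemma 4.1.** There are $L$ and a linear right inverse $E$ of $\mathcal L$ on $t>0$ such that, for $(Y,Y')=(H^{-5/4},H^{1/4})$ and $(Y,Y')=(L^8,C^{3/2})$,
$$\|Eg(t)\|_{Y'}\le C\sum_{l=0}^\infty k(t-l)\sup_{[l,l+1]}\|g\|_Y .$$
Here $k(s)=e^{-\gamma_0s}$ for $s\ge0$, and $k(s)=\langle s\rangle^L$ for $s<0$.

*Proof.* It suffices to treat $g$ supported in $[l,l+1]$. Solve $\mathcal Lw=g$ on $\mathbb R$ by Laplace inversion along $\operatorname{Re}\zeta=-\gamma$. By (c) and Cauchy's theorem, $w$ does not depend on $\gamma\in(0,\gamma_0]$. By Plancherel's theorem,
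$$\|e^{\gamma t}w\|_{L^2H^{3/4}}\le C\gamma^{-L_0}\|e^{\gamma t}g\|_{L^2H^{-5/4}}.$$
Also $\|\mathcal Kw(t)\|_{L^p}\le C\int_t^\infty\|w\|_{L^p}$.

For small $\epsilon$, the semigroup $e^{-t\mathcal S/\epsilon}$ decays faster than $e^{-t}$. It has integrable singularities as a map $H^{-5/4}\to H^{1/4}$, $L^2\to L^8$ and $L^8\to C^{3/2}$. Duhamel's formula, used once for the first pair and twice for the second, gives
$$\|w(t)\|_{Y'}\le C\gamma^{-L_0-2}e^{-\gamma(t-l)}\sup\|g\|_Y.$$
Take $\gamma=\gamma_0$ for $t\ge l$, and $\gamma=\gamma_0/\langle t-l\rangle$ otherwise. $\square$

Fix $\sigma_*\in(0.9,1)$ with $(L+10)(1-\sigma_*)\le1/18$, and a sequence $1>\sigma_0>\sigma_1>\dots>\sigma_*$. A quantity is *$\sigma$-negligible* if it is $O(e^{-ct^\sigma})$ for some $c>0$. Throughout, $\sigma\in[\sigma_*,\sigma_0]$. Put
$$\|v\|_{\mathcal V}=\sup_{t\ge0}\big(\langle t\rangle^{3/2}\|v\|_{L^\infty}+\|v\|_{C^{3/2}}\big),\qquad\Lambda(t,s)=\langle s-t\rangle^4e^{s^{4/5}-t^{4/5}}.$$
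Call $u$ *admissible* if it is continuous and $\|u-\bar u\|_{\mathcal V}\le1$. Its flow from time $t$ to time $s$ is denoted $\Phi_{s,t}$. After time $t$, $\bar\psi$ varies along trajectories by at most $C\|u-\bar u\|_{\mathcal V}\langle t\rangle^{-1/2}$.

**Lemma 4.2.** Let $A$ be a twist annulus, let $u,u'$ be admissible, and let $0\le t\le s$. Then $\Phi_{t,s}|_A$ and its inverse have $C^{3/2}$ norm at most $C_A\Lambda(t,s)$. If $\Phi_{s,t}x$ and $\Phi'_{s,t}x$ both lie in $A$, their distance is at most $C_A\Lambda(t,s)\|u-u'\|_{L^\infty_{t,x}}$.

*Proof.* Trajectories that lie in $A$ at time $s$ lie in a slightly larger annulus at all times $r\in[T_A,s]$, for some $T_A\ge1$. The times before $T_A$ only affect the constant.

By interpolation, $\|\nabla(u-\bar u)(r)\|_{L^\infty}\le Cr^{-1/2}$. The difference of two such trajectories therefore satisfies
$$|\dot{\delta h}|\le Cr^{-1/2}(|\delta h|+|\delta\phi|),\qquad|\dot{\delta\phi}|\le C|\delta h|+Cr^{-1/2}|\delta\phi|.$$
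Let $\gamma(r)=\max(r^{-1/4},\langle s-t\rangle^{-1})$. The logarithmic derivative of $|\delta h|+\gamma|\delta\phi|$ is $O(\gamma)$. So, within $[t,s]$, distances are distorted by at most
$$\Lambda_0=C\langle s-t\rangle\exp\big(C(s^{3/4}-t^{3/4})\big).$$
Duhamel's formula for the variational equation bounds the $C^{1/2}$ seminorms of the derivatives by $C\langle s-t\rangle\Lambda_0^{5/2}\le C\Lambda$. The last claim follows from the same differential inequality with a source term. $\square$

We will use the following consequence.

**(T)** Let $u$ be admissible. Suppose that $f=(\partial_t+u\cdot\nabla)\tilde g$ is supported in finitely many twist annuli and is $\sigma$-negligible in $L^\infty$ or in $C^{5/4}$. Then
$$g=\tilde g+\int_t^\infty f(s)\circ\Phi_{s,t}\,ds$$
is the unique function transported by $u$ with $g-\tilde g\to0$ uniformly. The difference $g-\tilde g$ is $\sigma$-negligible in the same norm as $f$.

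The next lemma says that a well-mixed density produces little feedback.

**Lemma 4.3.** Let $A$ be a twist annulus and let $u,u'$ be admissible. Let $\theta$ be a Lipschitz function supported on points whose $u'$-trajectories, started at time $s$, approach $\pm A$. Then, for divergence-free $w$ and $t\le s$,
$$\|(w\cdot\nabla\theta)\circ\Phi_{s,t}\|_{H^{-5/4}}\le C(A)\langle s\rangle^{-1/18}\Lambda(t,s)^2\big(\|\theta\|_{L^\infty}+\langle s\rangle^{1/2}\|\theta\|_{H^{-1}}\big)\|w\|_{H^{1/4}}.$$

*Proof.* For large $s$, depending only on $A$, there is a fixed cutoff $\chi$ that is supported in slightly larger twist annuli and equals $1$ on $\operatorname{supp}\theta$. For the remaining $s$ take $\chi=1$.

Testing against $\varphi$ gives $-\int\theta\,w\cdot g$, where $g=\chi\nabla(\varphi\circ\Phi_{t,s})$. We have $\|g\|_{H^{1/4}}\le C\Lambda^2\|\varphi\|_{H^{5/4}}$. This follows from Lemma 4.2, by interpolating the composition operator between $L^2$ and $H^1$ and using that $C^{1/2}$ functions multiply $H^{1/4}$.

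Splitting $w$ and $g$ at frequency $J$ and using Bernstein's inequality gives
$$\Big|\int\theta\,w\cdot g\Big|\le C\big(J^{-1/4}\|\theta\|_{L^\infty}+J^2\|\theta\|_{H^{-1}}\big)\|w\|_{H^{1/4}}\|g\|_{H^{1/4}}.$$
Take $J=\langle s\rangle^{2/9}$. $\square$

## 5. Approximate solutions

A *packet* consists of a twist annulus $A_j$ with action-angle coordinates, an integer $N_j$, and a profile
$$f_j(h,z)=a_j(h,z)\cos(2\pi N_jz),\qquad z\in\mathbb R/\mathbb Z.$$
Here $a_j$ is a real trigonometric polynomial in $z$ of degree less than $N_j$. Its coefficients are in $G$ and are compactly supported in the interior of $A_j$. We extend $f_j$ oddly to $-A_j$.

Take $n$ packets such that $K,\pm A_1,\dots,\pm A_n$ are disjoint. We let $N=N_n$ vary and keep everything else fixed. The value $N=\infty$ means that $f_n$ is replaced by $0$. Superscripts indicate the dependence on $N$.

**Proposition 5.1.** There are smooth $\tilde u$ and $\tilde\rho=\sum_{j=0}^n\tilde\rho_j$ on $t\ge0$, and a phase $\tilde Z$ on $A_n$, with the following properties. Constants are independent of $N$, and negligible means $\sigma_0$-negligible.

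**(W1)** $\|\tilde u\|_{C^2}\le C$ and $\|\tilde\rho_j\|_{C^1}\le C\langle t\rangle$. The function $\tilde\rho_0-\bar\rho$ is supported in $K$ and tends to $0$ uniformly. For $j\ge1$, $\tilde\rho_j$ is supported in a fixed compact subset of the interior of $\pm A_j$, and $\|\tilde\rho_j\|_{H^{-1}}\le C\langle t\rangle^{-1}$.

**(W2)** $\mathcal R(\tilde u,\tilde\rho)$ is negligible in $L^8$, and $(\partial_t+\tilde u\cdot\nabla)\tilde\rho_j$ is negligible in $L^\infty$. The latter is also negligible in $C^2$, and $\|\tilde\rho_j\|_{C^3}\le C\langle t\rangle^3$. For $j=n$ these last two bounds carry a factor $N^2$.

**(W3)** Uniformly in $t$, the following are $O(1/N)$: the difference $\tilde u^N-\tilde u^\infty$ in $\mathcal V$ and in $C^2$; its time derivative in $L^\infty$; $\tilde\rho_j^N-\tilde\rho_j^\infty$ in $L^\infty$; and $\tilde Z^N-\tilde Z^\infty$ in $C^1$.

**(W4)** On $A_n$, $\tilde Z=\phi-\Omega t+O(\langle t\rangle^{-1})$ in $C^2$, the function $(\partial_t+\tilde u^\infty\cdot\nabla)\tilde Z^\infty$ is negligible in $C^1$, and
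$$\nabla\tilde\rho_n=\big[-2\pi a_n(h,\tilde Z)\sin(2\pi N\tilde Z)+O(\langle t\rangle^{-1}+N^{-1})\big]\nabla\tilde Z+O(N^{-1}).$$
The bracket is a scalar.

**(W5)** $\tilde\rho_n^\infty=0$. The functions $\tilde u^\infty$ and $\tilde\rho_j^\infty$ differ negligibly, in every $C^k$, from those constructed for the first $n-1$ packets.

*Proof.* **Step 1: the equations.** Let $\nu=1/N_j$ and $f=f_j$ on $\pm A_j$. We look for
$$\psi=\psi^\flat+\nu t^{-3}Q(t,x,Z),\qquad\rho=\bar\rho+t^{-2}S(t,x)+\nu R(t,x,Z),\tag{5.1}$$
where $\psi^\flat=\bar\psi+t^{-2}P(t,x)$ and $Z=\phi-\Omega t+Y(t,x)$.

The five unknowns are formal power series in $1/t$. The functions $Y,Q,R$ are defined on the packet annuli, and $Q,R$ have zero mean in $z$. The function $S$ is supported in these annuli and $K$. We take $P,Q,Y$ even in $x$ and $R,S$ odd.

We require $Z$ to be transported by $\nabla^\perp\psi^\flat$. Below, $\nabla$, $\partial_t$ and $\{\cdot,\cdot\}$ act at fixed $z$. The true gradient is $t\nabla_\sharp$, where
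$$\nabla_\sharp=-\nabla\Omega\,\partial_z+t^{-1}\big(\nabla+\nabla(\phi+Y)\,\partial_z\big),\qquad\Delta_\sharp=\nabla_\sharp\cdot\nabla_\sharp.$$
The true bracket of $Q$ and $R$ is $B_0+tB_1$, where
$$B_0=\{Q,R\}+Q_z\{\phi+Y,R\}+R_z\{Q,\phi+Y\},\qquad B_1=\Omega'(Q_\phi R_z-Q_zR_\phi).$$
Write $\langle g\rangle_z$ for the mean in $z$, and $g^\circ=g-\langle g\rangle_z$. Integration by parts gives $\langle B_1\rangle_z=-\Omega'\partial_\phi\langle RQ_z\rangle_z$.

Put $\mathcal D=\partial_t+\Omega\partial_\phi$ and $\mathcal MP=-\Delta^2P+\epsilon(\{\bar\psi,\Delta P\}+\{P,\Delta\bar\psi\})$. The equation for $Z$, and the oscillating and mean parts of the transport equation and of (2.2), are
$$\begin{aligned}
\mathcal DY&=-t^{-1}\partial_\phi(\Omega'P)-t^{-2}\{P,\phi+Y\},\\
\mathcal DR&=-t^{-2}\big(\{P,R\}+t^{-2}\nabla_\sharp^\perp Q\cdot\nabla S+\nu(B_1+t^{-1}B_0)^\circ\big),\\
\Delta_\sharp^2Q+(\nabla_\sharp R)_1&=\epsilon t^{-1}(\partial_t+\{\psi^\flat,\cdot\})(t^{-1}\Delta_\sharp Q)+\epsilon t^{-3}\big(\nabla_\sharp^\perp Q\cdot(\nabla\Delta\psi^\flat+\nu\nabla_\sharp\Delta_\sharp Q)\big)^\circ,\\
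(\mathcal D-2/t)S&=\partial_\phi\big(\bar\rho'(h)P+\nu^2\Omega'\langle RQ_z\rangle_z\big)-t^{-1}\big(\nu^2\langle B_0\rangle_z+t^{-1}\{P,S\}\big),\\
\mathcal MP-\partial_1S&=-\epsilon\nabla\cdot\big((\partial_t-2/t)\nabla P+t^{-2}\Delta P\,\nabla^\perp P+\nu^2t^{-1}\langle\Delta_\sharp Q\,\nabla_\sharp^\perp Q\rangle_z\big).
\end{aligned}\tag{5.2}$$

**Step 2: Banach algebras of formal series.** Let $\chi\in G$ equal $1$ on all the annuli, including those of $K$, and be supported close to them. Let $X_1,\dots,X_4$ be the vector fields $\chi\partial_h$, $\chi\partial_\phi$, $(1-\chi)\partial_1$, $(1-\chi)\partial_2$. They span every tangent plane. Let $X_0=\nu\partial_z$.

Put $\lambda=1/\sigma_0>1$. With $X^I$ ranging over words in these fields, and $i=0,-1,-2$, define
$$|g|_k=\max_{|I|=k}\sup_z\|X^Ig\|_{H^2_x},\qquad\Big\|\sum_jg_jt^{-j}\Big\|_{\mathcal A^i}=\sum_{j,k\ge0}\tau^jr^k\frac{(1+j+k)^{\lambda i}}{(j+k)!^\lambda}|g_j|_k .$$
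Each $\mathcal A^i$ is an algebra, with a constant independent of $r,\tau,N$. Indeed, put $p=j_1+k_1$ and $p'=j_2+k_2$. In Leibniz's rule $\binom{k_1+k_2}{k_1}\le\binom{p+p'}p$, and $\binom{p+p'}p^{1-\lambda}(1+\min(p,p'))^{2\lambda}$ is bounded.

Functions in $G$ satisfy $|g|_k\le C^{k+1}k!^\lambda$. So does $f$, uniformly in $N$. We fix $r$ small, so that $f$ and all fixed coefficients lie in $\mathcal A^0$, and then take $\tau$ small. Shifting indices shows that:

- $X_0$ and $\nabla$ are bounded from $\mathcal A^i$ to $\mathcal A^{i-1}$;
- multiplication by $t^{-1}$ has norm $O(\tau)$ from $\mathcal A^{i-1}$ to $\mathcal A^i$;
- $\partial_t$ has norm $O(\tau)$ on $\mathcal A^i$.

On the annuli, the means and the mean-zero primitives in $\phi$ and in $z$ commute with all the $X$'s. They are therefore bounded on each $\mathcal A^i$.

On functions with zero mean in $\phi$, we invert $\mathcal D$ and $\mathcal D-2/t$ by a Neumann series around $\Omega\partial_\phi$. On functions independent of $\phi$, we integrate term by term. This shows that:

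- $\mathcal D^{-1}\partial_\phi$ and $(\mathcal D-2/t)^{-1}\partial_\phi$ both equal $\Omega^{-1}(1-\langle\cdot\rangle_\phi)+O(\tau)$ on $\mathcal A^i$;
- $(\mathcal D-2/t)^{-1}t^{-1}$ is bounded on $\mathcal A^i$;
- $\mathcal D^{-1}t^{-2}$ has norm $O(\tau)$ from $\mathcal A^{-1}$ to $\mathcal A^0$.

Next let $\mathcal T=\mathcal M-\partial_1F'(1-\langle\cdot\rangle_\phi)$. By Proposition 3.1(b), it is invertible on even functions of mean zero. Add a finite-rank operator with trigonometric polynomial kernel, acting only on constants and odd functions, so that $\mathcal T:H^5\to H^1$ becomes invertible.

The coefficients of $\mathcal T$ are Gevrey, and $\langle\cdot\rangle_\phi$ commutes with the $X$'s on $K$. Hence the iterated commutators satisfy $\|\mathrm{ad}_X^I\mathcal T\|\le C^{|I|+1}|I|!^\lambda$. Let $b_k=\max_{|I|=k}\|\mathrm{ad}_X^I\mathcal T^{-1}\|/k!^\lambda$. Leibniz's rule for $\mathcal T\mathcal T^{-1}=1$ gives $b_k\le\sum_{j=1}^kC^{j+1}b_{k-j}$, so $b_k\le C^{k+1}$ with a larger $C$.

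The Leibniz estimate used for products now shows, for small $r$, that $\nabla^l\mathcal T^{-1}\nabla$ is bounded on $\mathcal A^{-1}$ for $l\le3$.

**Step 3: the fixed point.** We use the norms corresponding to
$$Y,\ R,\ \partial_z^3Q\in\mathcal A^0,\qquad S,\ \nabla^lP\in\mathcal A^{-1}\quad(l\le3).$$
Since $\nu R_z=X_0R$, both $\nu B_0$ and $\nu B_1$ are bounded in $\mathcal A^{-1}$ uniformly in $N$.

Apply $\partial_z^{-1}$ to the third equation of (5.2), and substitute the fourth into the fifth. By Step 2, the system with $R\to f$ and $Y\to0$ at infinity takes the form
$$Y=\mathcal O,\qquad R=f+\mathcal O,\qquad\partial_z^3Q=|\nabla\Omega|^{-4}(\partial_1\Omega)R+\mathcal O,$$
$$P=\mathcal T^{-1}\partial_1S_1+\mathcal O,\qquad S=F'(P-\langle P\rangle_\phi)+S_1+\mathcal O .$$
Here
$$S_1=\nu^2(\mathcal D-2/t)^{-1}\big(\partial_\phi(\Omega'\langle RQ_z\rangle_z)-t^{-1}\langle B_0\rangle_z\big)$$
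depends only on $(Y,R,Q)$ and is $O(\nu)$ in $\mathcal A^{-1}$. Each $\mathcal O$ is a polynomial map of the unknowns whose size and Lipschitz constant on bounded sets are $O(\tau)$, uniformly in $N$. Each $\mathcal O$ also raises the order in $1/t$.

Apart from the $\mathcal O$ terms, the system is triangular. Substituting each equation into the following ones gives a contraction on a fixed ball, for small $\tau$ independent of $N$. The solution is also the unique formal fixed point, since the coefficients are determined recursively.

The iteration keeps $Q$ and $R$ supported on the streamlines that support the coefficients of the $a_j$. It keeps $S$ supported on these streamlines and on $\operatorname{supp}\nabla\bar\rho$.

The restrictions of $Q$ and $R$ to $\pm A_n$ enter the other equations only through terms of size $O(1/N)$. All other components therefore differ by $O(1/N)$ from their values at $N=\infty$. In particular, $S=O(1/N)$ on $A_n$.

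**Step 4: summation.** The coefficients of the series involved satisfy $|g_j|_k\le C_k(C_1(1+j)^\lambda)^j$, with $C_1\ge1$ independent of $k$ and $N$. Let $\chi_0$ be smooth, zero on $[0,1]$ and one on $[2,\infty)$. Replace each series by the function
$$\sum_j\chi_0\Big(\frac t{4C_1(1+j)^\lambda}\Big)g_jt^{-j}.$$
Its $j$-th term is $O(4^{-j})$ in each norm $|\cdot|_k$. The sum thus differs negligibly from the truncation of the series at order $ct^{1/\lambda}$, and the same is true of its time derivative. It follows that summation commutes, up to negligible errors, with products, with $\partial_t$, and with multiplication by $t^{-1}$.

Define $\tilde u$, $\tilde\rho$ and $\tilde Z$ by (5.1). Let $\tilde\rho_0=\bar\rho+t^{-2}S1_K$, and let $\tilde\rho_j$ be the part of $\tilde\rho-\bar\rho$ on $\pm A_j$.

In the residuals of (2.2) and of the transport equation, the highest $z$-derivatives occur as $\nu\partial_z^4Q=X_0\partial_z^3Q$ and $\nu R_z=X_0R$. So the residuals are negligible in $L^\infty$, uniformly in $N$. Each further derivative costs at most a factor $CN_j\langle t\rangle$. This gives (W2).

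For large $t$ we have $|\nabla\tilde Z|\ge ct$ and $|\nabla^2\tilde Z|\le Ct$. Since $R$ has zero mean in $z$, one integration by parts gives the $H^{-1}$ bound in (W1).

The derivatives of order $l\le2$ of the oscillating velocity are $\nu t^{l-2}\nabla_\sharp^l\nabla_\sharp^\perp Q=O(\nu t^{l-2})$. With Step 3, this gives the rest of (W1) and (W3). Property (W4) follows from the first equation of (5.2) and from $X_0R=X_0f+O(1/t)$. Property (W5) follows from formal uniqueness. $\square$

## 6. Adding one packet

Let $\eta\in(0,1/3)$ be a small constant that depends only on the steady state. We require in particular that, if $\|u-\bar u\|_{\mathcal V}\le3\eta$, every trajectory that meets $\operatorname{supp}\nabla\bar\rho$ stays in $K$ at all times.

A solution $(u,\rho)$ of (2.1) on $t\ge0$ is *of generation $n$* if, for some $n$ packets, $\rho=\sum_{j=0}^n\rho_j$ with each $\rho_j$ transported by $u$, and:

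**(G1)** $u-\tilde u$ is $\sigma_n$-negligible in $L^2$, and $\rho_j-\tilde\rho_j\to0$ uniformly.

**(G2)** $\|u-\bar u\|_{\mathcal V}<\eta$ and, for $j\ge1$,
$$C(A_j)\sup_t\big(\|\rho_j\|_{L^\infty}+\langle t\rangle^{1/2}\|\rho_j\|_{H^{-1}}\big)<2^{-j}\eta,$$
where $C(A_j)$ is the constant of Lemma 4.3.

By interpolation and (T), $u-\tilde u$ and $\rho_j-\tilde\rho_j$ are then $\sigma_n$-negligible in $C^{5/4}$. The gradients $\nabla\rho_j(t)$ have disjoint supports, since they are carried by trajectories that end in disjoint annuli. The steady state is of generation $0$.

Put $T_N=(\log N)^{9/8}$. Then $\Lambda(0,T_N)=N^{o(1)}$, while negligible quantities are smaller than every power of $1/N$ for $t\ge T_N$.

**Proposition 6.1.** Let $(u,\rho)$ be of generation $n-1$. Add a packet with annulus $A_n$, amplitude $a_n$ and frequency $N$. For large $N$ there is a solution $(u^N,\rho^N)$ of generation $n$ with $\|u^N-u\|_{\mathcal V}\le CN^{-c}$. For $j<n$, $\rho_j^N\to\rho_j$ in $C^1$, locally uniformly in time.

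*Proof.* Constants are independent of $N$ and of $w$ below. The constants denoted $C_0$ depend only on the steady state.

Let $\sigma=\sigma_n$, $u^a=u+\tilde u^N-\tilde u^\infty$, and $\|w\|_\sigma=\sup_te^{t^\sigma}\|w\|_{H^{1/4}}$. The set of continuous velocities
$$\mathcal B=\{w:\ \|w\|_\sigma\le N^{-1/5},\ \sup_t\|w\|_{C^{3/2}}\le\eta\}$$
is complete for $\|\cdot\|_\sigma$. For $w\in\mathcal B$, interpolation gives
$$\|w(t)\|_{C^{5/4}}\le CN^{-1/50}e^{-t^\sigma/10}.\tag{6.1}$$
Hence $\|u^a+w-\bar u\|_{\mathcal V}\le3\eta$ for large $N$.

By (G1) and (W5), $u^a+w-\tilde u^N=(u-\tilde u^\infty)+w$ is $\sigma$-negligible in $C^{5/4}$. So (T) gives functions $\rho_j[w]$ transported by $u^a+w$, with $\rho_j[w]-\tilde\rho_j^N$ $\sigma$-negligible in $L^\infty$. For $w=0$ this difference is $\sigma_{n-1}$-negligible. Put $\rho[w]=\sum_j\rho_j[w]$.

With the convention $\rho_n=0$, we claim that
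$$\sup_t\|\rho_j[w]-\rho_j\|_{L^\infty}\le CT_N^2\big(N^{-1}+\|w\|_{L^\infty_{t,x}}\big).\tag{6.2}$$
For $t\ge T_N$ this follows from (W3). For earlier times, integrate the equation for the difference backward from $T_N$, using $\|\nabla\rho_j\|_{L^\infty}\le C\langle t\rangle$.

For $j\ge1$, (W1) also gives $\|\rho_j[w]-\rho_j\|_{H^{-1}}\le C\langle t\rangle^{-1}$. Together with (6.2), this shows that every $\rho_j[w]$, $j\geq1$, satisfies the inequality in (G2) when $N$ is large.

With $v=u^a-\bar u$, the equation $\mathcal R(u^a+w,\rho[w])=0$ reads $\mathcal Lw=\mathcal N(w)$, where
$$\mathcal N(w)=-\mathcal R(u^a,\rho[0])+\mathbb P\big[(\rho[w]-\rho[0]-\mathcal Kw)e_2-\epsilon\nabla\cdot(v\otimes w+w\otimes v+w\otimes w)\big].$$
We show that $E\mathcal N$ is a contraction of $\mathcal B$.

*Lipschitz estimate.* Let $w,w'\in\mathcal B$, and let $\Phi$ be the flow of $u^a+w$. Then
$$(\rho_j[w]-\rho_j[w'])(t)=\int_t^\infty\big((w-w')\cdot\nabla\rho_j[w']\big)(s)\circ\Phi_{s,t}\,ds.$$
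For $j\ge1$ we apply Lemma 4.3. By (G2), the resulting constants sum to at most $\eta$.

For $j=0$, write $\rho_0[w']=\bar\rho+\theta$. The function $\theta(s)$ is supported on trajectories that stay in $K$, and $\|\theta(s)\|_{L^\infty}\le C_0\eta\langle s\rangle^{-1/2}$. So Lemma 4.3 applies to it as well.

The term with $\bar\rho$ differs from $\mathcal K(w-w')$ only through the flow. On $\operatorname{supp}\nabla\bar\rho$, action-angle coordinates give
$$|\Phi_{t,s}-\bar\Phi_{t-s}|\le C_0\eta\langle s-t\rangle\langle t\rangle^{-1/2},$$
so (2.3) bounds this difference. The terms with $\otimes$ are estimated in $H^{-1}$, using $|v|+|w|+|w'|\le C_0\eta\langle t\rangle^{-3/2}$.

Finally, the substitution $y=s^\sigma-t^\sigma$ gives $\int_t^\infty\Lambda^2e^{-s^\sigma}ds\le C_0\langle t\rangle^{9(1-\sigma)}e^{-t^\sigma}$. Altogether,
$$\|\mathcal N(w)-\mathcal N(w')\|_{H^{-5/4}}\le C_0\eta\,\langle t\rangle^{-1/18+9(1-\sigma)}e^{-t^\sigma}\|w-w'\|_\sigma .$$
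By Lemma 4.1, applying $E$ costs a further factor $C_0\langle t\rangle^{(L+1)(1-\sigma)}$. These constants are uniform for $\sigma\in[\sigma_*,\sigma_0]$. By the choice of $\sigma_*$, the Lipschitz constant of $E\mathcal N$ is at most $C_0\eta$. We take $\eta$ so small that this is at most $1/2$.

*Invariance of $\mathcal B$.* The residual $\mathcal R(u^a,\rho[0])$ equals
$$\mathcal R(u,\rho)+\mathcal R(\tilde u^N,\tilde\rho^N)-\mathcal R(\tilde u^\infty,\tilde\rho^\infty)$$
up to terms bilinear in $u-\tilde u^\infty$ and $\tilde u^N-\tilde u^\infty$, and terms linear in $\rho[0]-\tilde\rho^N$ and $\rho-\tilde\rho^\infty$. So it is $\sigma_{n-1}$-negligible in $L^8$.

It is also $O(T_N^2/N)$, by comparison with $\mathcal R(u,\rho)=0$, using (W3) and (6.2). The geometric mean of the two bounds gives $\|E\mathcal N(0)\|_\sigma\le CN^{-1/4}$, because $\sigma<\sigma_{n-1}$. With the Lipschitz estimate, we get $\|E\mathcal N(w)\|_\sigma\le N^{-1/5}$ for large $N$.

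In the same way, (6.1) and (6.2) give $\|\mathcal N(w)\|_{L^8}\le CN^{-c}e^{-ct^\sigma}$. By Lemma 4.1, $\|E\mathcal N(w)\|_{C^{3/2}}\le CN^{-c}\le\eta$.

Let $w$ be the fixed point. Then $u^N=u^a+w$ and $\rho_j^N=\rho_j[w]$ form a solution of generation $n$, and $\|u^N-u\|_{\mathcal V}\le CN^{-c}$. For $j<n$, (T) bounds $\rho_j^N$ in $C^{5/4}$ on bounded time intervals, uniformly in $N$. So (6.2) implies convergence in $C^1$. $\square$

## 7. Proof of Theorem A

**Proposition 7.1.** There is $c_*>0$, depending only on the steady state, such that $A_n$ and $a_n$ in Proposition 6.1 can be chosen with
$$\lim_{N\to\infty}\|\nabla\rho_n^N(0)\|_{L^2}=n^{-2},\qquad\lim_{N\to\infty}\|\nabla\rho_n^N(n)\|_{L^2}\ge c_*n^{-2}e^{c_*n}.$$

*Proof.* Let $\Phi$ be the flow of the given velocity $u$ of generation $n-1$.

**Step 1: the annulus.** The field $u-\bar u$ is $O(\eta)$ in $C^1$ and tends to $0$ uniformly. For small $\eta$, the standard persistence of a hyperbolic equilibrium under nonautonomous perturbations gives a trajectory $x(t)\to x_*$ that stays near $x_*$. Invariance of the unstable cone gives $\|D\Phi_{t,0}(x(0))\|\ge4c_*e^{c_*t}$.

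Choose $\kappa$ so small that $W_\kappa$ misses $K$ and the earlier annuli. This is possible because $\overline{W_\kappa}$ shrinks to the separatrix. Let $O$ be a small disc about $x(0)$ on which $\|D\Phi_{n,0}\|\ge3c_*e^{c_*n}$, and whose trajectories eventually remain in $W_{\kappa/2}$.

The uniform limit $\lim_{t\to\infty}\bar\psi\circ\Phi_{t,0}$ is continuous. It is not constant on $O$, since otherwise $\Phi_{t,0}(O)$ would shrink onto a level set of area zero. So it takes uncountably many values on $O$. By Proposition 3.1(a), some trajectory from $O$ converges to a streamline interior to a twist annulus $A_n\subset W_\kappa$.

**Step 2: asymptotic coordinates.** Let $U$ be the open set of initial points whose trajectories converge to streamlines interior to $A_n$. It meets $O$. On $U$ define
$$\Xi=(h_\infty,z_\infty)=\lim_{s\to\infty}\Xi_s,\qquad\Xi_s=(h,\phi-\Omega s)\circ\Phi_{s,0}.$$
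By (W4) and (G1), $(\partial_t+u\cdot\nabla)\tilde Z^\infty$ is negligible in $C^1(A_n)$. By Lemma 4.2, $\tilde Z^\infty(s)\circ\Phi_{s,0}$ therefore converges in $C^1_{\rm loc}(U)$. Thus $z_\infty$ exists and is $C^1$. Replacing $\phi$ by $\phi+\beta h$ replaces $z_\infty$ by $z_\infty+\beta h_\infty$, so $h_\infty$ is $C^1$ too.

The maps $\Xi_s$ are injective and preserve area, and they converge locally uniformly. Hence $\Xi$ cannot map a closed disc to a null set. So $D\Xi(x^0)$ is invertible at some $x^0\in O\cap U$.

By varying $\beta$ we can give $\nabla z_\infty(x^0)$ any direction except one. Since $\det D\Phi_{n,0}=1$, we can thus arrange that
$$|(D\Phi_{n,0})^{-T}\nabla z_\infty|\ge2c_*e^{c_*n}|\nabla z_\infty|>0\tag{7.1}$$
on a small disc $B$ about $x^0$ on whose closure $\Xi$ is a diffeomorphism.

By stability of the degree, some open neighborhood $B'$ of $\Xi(x^0)$ lies in $\Xi_s(B)$ for all large $s$. Injectivity of $\Xi_s$ then gives $\Xi^{-1}(B')\subset B$.

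**Step 3: the limit $N\to\infty$.** Fix any amplitude $a_n$. For large $N$, the support of $\rho_n^N(0)$ lies in a fixed compact subset of $\pm U$. Indeed, from a fixed large time on, the support of $\rho_n^N$ stays uniformly inside $\pm A_n$, and the flows converge on bounded time intervals.

Work on a slightly larger compact subset of $U$. By Lemma 4.2, the difference $\Phi^N_{T_N,0}-\Phi_{T_N,0}$ is $O(N^{-c})$ in $C^0$ and $N^{o(1)}$ in $C^{3/2}$. So it is $O(N^{-c'})$ in $C^1$. With (W3) and (W4), this gives
$$z_N:=\tilde Z^N(T_N)\circ\Phi^N_{T_N,0}\to z_\infty\quad\text{in }C^1.$$
By (T) and (W2), $\rho_n^N(T_N)-\tilde\rho_n^N(T_N)=O(1/N)$ in $C^1$. Pulling (W4) back from time $T_N$ gives, uniformly,
$$\nabla\rho_n^N(0)=-2\pi\,a_n(\Xi)\sin(2\pi Nz_N)\nabla z_\infty+o(1).$$
Moreover, $\cos(4\pi Nz_N)\nabla z_N=\nabla\sin(4\pi Nz_N)/(4\pi N)$ tends weakly to $0$. So $\sin^2(2\pi Nz_N)$ tends weakly to $1/2$ where $\nabla z_\infty\ne0$. Counting the reflected part as well, we obtain, for each fixed $t$,
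$$\|\nabla\rho_n^N(t)\|_{L^2}^2\to J(t):=4\pi^2\int_Ua_n(\Xi)^2\,|(D\Phi_{t,0})^{-T}\nabla z_\infty|^2dx .$$

If $a_n$ were a continuous bump at $\Xi(x^0)$ supported in $B'$, then (7.1) would give $J(n)\ge4c_*^2e^{2c_*n}J(0)>0$. Approximate such a bump uniformly by a permitted amplitude, keeping the support in $h$ in a fixed compact set. Then $J(n)\ge c_*^2e^{2c_*n}J(0)>0$. Finally, rescale $a_n$ so that $J(0)=n^{-4}$. $\square$

**Conclusion.** Starting from the steady state, construct solutions $(u^{(n)},\rho^{(n)})$ of generation $n$ by Propositions 6.1 and 7.1. At step $n$, take $N$ so large that
$$\|u^{(n)}-u^{(n-1)}\|_{\mathcal V}+\sum_{j<n}\sup_{t\le n}\|\rho_j^{(n)}-\rho_j^{(n-1)}\|_{C^1}+\|\rho_n^{(n)}\|_{L^\infty}\le2^{-n},$$
$$\|\nabla\rho_n^{(n)}(0)\|_{L^2}\le2n^{-2},\qquad\|\nabla\rho_n^{(n)}(n)\|_{L^2}\ge\tfrac12c_*n^{-2}e^{c_*n}.$$
Then $u^{(n)}$ converges to an admissible $u$. Each $\rho_j^{(n)}$ converges in $C^1$, locally uniformly in time, to a function $\rho_j$ transported by $u$.

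We have $\sum_j\|\rho_j(0)\|_{H^1}<\infty$, and $u$ is uniformly Lipschitz. So $\rho=\sum_j\rho_j$ converges in $H^1$ at every time. It is the locally uniform limit of $\rho^{(n)}$, and hence $(u,\rho)$ solves (2.1).

The gradients $\nabla\rho_j(t)$ are mutually orthogonal in $L^2$. Therefore
$$\|\nabla\rho(n)\|_{L^2}\ge\|\nabla\rho_n(n)\|_{L^2}\ge\tfrac12c_*n^{-2}e^{c_*n}-2^{-n}.$$
Since $\log\|\nabla\rho(t)\|_{L^2}$ is Lipschitz in $t$, it follows that $\|\nabla\rho(t)\|_{L^2}\ge ce^{ct}$ for all $t\ge0$.

The force $\rho e_2-\epsilon u\cdot\nabla u$ is bounded in $H^{1/4}$ on bounded time intervals, uniformly in $\epsilon$. By Duhamel's formula, $u\in L^\infty_{\rm loc}([1,\infty);H^2)$, and $\|(u,\rho)(1)\|_{H^2\times H^1}\le C$ uniformly in $\epsilon$.

Thus $\epsilon(u,\rho)(1+\epsilon t,x)$ is the solution of (1.1) on $\mathbb T^2$ with data of size $O(\epsilon)$. These data are odd, so they have mean zero. This proves Theorem A. $\square$

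## 8. The upper bounds

In both cases we use
$$\|\nabla\rho(t)\|_{L^2}\le\|\nabla\rho_0\|_{L^2}\exp\int_0^t\|\nabla u\|_{L^\infty}\,ds,$$
together with $\|\rho(t)\|_{L^p}=\|\rho_0\|_{L^p}\le C\sqrt p$ for $2\le p<\infty$.

### Proof of Theorem B

As in [KPY], we exploit the finiteness of the total dissipation. Let $\mathsf A$ be the Stokes operator. In both settings $\|\mathsf A^{1/2}u\|_{L^2}\simeq\|u\|_{H^1}$. Also $\sup_t\|u\|_{H^2}\le C$, by [J] and [KW, Theorems 4.1 and 5.1]. The identity
$$\frac d{dt}\Big(\tfrac12\|u\|_{L^2}^2-\int x_2\rho\Big)=-\|\mathsf A^{1/2}u\|_{L^2}^2$$
gives $u\in L^2(0,\infty;H^1)$.

As in [KMZ], differentiate the velocity equation in time and test with $u_t$. We use
$$\Big|\int\rho_t\,\partial_tu_2\Big|\le\|\rho\|_{L^4}\|u\|_{L^4}\|\nabla u_t\|_{L^2},\qquad\Big|\int(u_t\cdot\nabla u)\cdot u_t\Big|\le C\|u\|_{H^1}\|u_t\|_{L^2}\|u_t\|_{H^1}.$$
These give
$$\frac d{dt}\|u_t\|_{L^2}^2+c\|u_t\|_{H^1}^2\le C\|u\|_{H^1}^2\big(1+\|u_t\|_{L^2}^2\big).$$
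By Gronwall's inequality, $u_t\in L^2(0,\infty;H^1)$.

Write $u=v+v'$ with $v=\mathsf A^{-1}\mathbb P(\rho e_2)$. Then
$$\|v'\|_{W^{2,4}}\le C\|u_t+u\cdot\nabla u\|_{L^4}\le C(\|u_t\|_{H^1}+\|u\|_{H^1}).$$
Hence $\int_0^t\|\nabla v'\|_{L^\infty}\le C\sqrt t$, and $\nabla v\in L^2(0,\infty;L^2)$.

To bound $\nabla v$ pointwise, we use the Schauder estimates
$$\|\mathsf A^{-1}\mathbb Pg\|_{C^{5/2}}\le C\|g\|_{C^{1/2}},\qquad\|\mathsf A^{-1}\mathbb P\nabla\cdot g\|_{C^{3/2}}\le C\|g\|_{C^{1/2}}.$$
For no-slip conditions, see [ADN, GM]. For Lions conditions they follow from the scalar Dirichlet problems for the vorticity and the stream function.

Extend $\rho$ by zero, and let $\varphi_\ell$ be a radial mollifier at a small scale $\ell$. Then
$$\rho=\varphi_\ell*\rho+\nabla\cdot(k_\ell*\rho),\qquad k_\ell=\nabla\Delta^{-1}(\delta_0-\varphi_\ell).$$
The kernel $k_\ell$ is supported in $|x|\le\ell$ and satisfies $|k_\ell|+|x||\nabla k_\ell|\le C/|x|$. Put $M_\ell=\inf_{8\le p\le\infty}\ell^{-2/p}\|\rho_0\|_{L^p}$. Hölder's inequality and scaling give
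$$\|\varphi_\ell*\rho\|_{C^{1/2}}\le C\ell^{-1/2}M_\ell,\qquad\|k_\ell*\rho\|_{C^{1/2}}\le C\ell^{1/2}M_\ell.$$
So, on the intersection of the domain with any ball of radius $\ell$ centered in it, $\nabla v$ is within $C\ell M_\ell$ of an affine function. On such a set, the supremum of an affine function is at most $C/\ell$ times its $L^2$ norm. Therefore
$$\|\nabla v\|_{L^\infty}\le C\big(\ell M_\ell+\ell^{-1}\|\nabla v\|_{L^2}\big),\qquad\int_0^t\|\nabla u\|_{L^\infty}\le C\big(t\ell M_\ell+\ell^{-1}\sqrt t\big).$$

Taking $p=8+\log(1/\ell)$ gives $M_\ell\le C\sqrt{\log(1/\ell)}$. For large $t$ we then choose $\ell=(t\log t)^{-1/4}$. If $\rho_0$ is bounded, then $M_\ell\le C$ and we choose $\ell=t^{-1/4}$. $\square$

### Proof of Theorem C

The vorticity satisfies $\omega_t-\Delta\omega=\nabla\cdot(\rho e_1-u\omega)$. The energy estimate and the $L^2$ and $L^8$ estimates for $\omega$ give
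$$\|u\|_{L^2}\le C\langle t\rangle,\qquad\|\omega\|_{L^2}^2+\|\omega\|_{L^8}^2+\int_0^t\|\nabla\omega\|_{L^2}^2\le C\langle t\rangle.$$
Hence $\|u\|_{L^\infty}\le C\langle t\rangle$. Duhamel's formula on $[\max(t-1,0),t]$ then gives
$$\|\omega(t)\|_{C^{1/2}}\le C\big(\langle t\rangle^{3/2}+t^{-3/8}\big).$$

For $J\geq2$, split $\nabla u$ at the frequencies $1/J$ and $J$. Applying Cauchy–Schwarz in Fourier space to the first two parts, we get
$$\|\nabla u\|_{L^\infty}\le C\big(J^{-1}\|\omega\|_{L^2}+\sqrt{\log J}\,\|\nabla\omega\|_{L^2}+J^{-1/2}\|\omega\|_{C^{1/2}}\big).$$
Take $J=(2+t)^3$ and integrate over $[0,t]$. This gives $\int_0^t\|\nabla u\|_{L^\infty}\le C\langle t\rangle\sqrt{\log(2+t)}$. $\square$
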